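\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Obstructions to Lipschitz isotopy on $4$-manifolds]{Obstructions to Lipschitz isotopy on $4$-manifolds from families Yang-Mills theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By work of Sullivan, outside dimension four two bi-Lipschitz homeomorphisms of a closed manifold which are topologically isotopic are isotopic through bi-Lipschitz homeomorphisms. We show that this is false in dimension four. For $n\ge 11$, the manifold $\#2\mathbb{CP}^2\#n\overline{\mathbb{CP}^2}$ has a diffeomorphism which is topologically isotopic to the identity, but no non-zero power of which is isotopic to the identity through bi-Lipschitz homeomorphisms. Moreover, no finite index subgroup of the automorphism group of its intersection form lifts to the Lipschitz mapping class group. The obstruction comes from counting reducible instantons for a family of measurable metrics.
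\end{abstract}

\maketitle

\section{Introduction}

For a closed smooth manifold $M$, let $Lip(M)$ be the group of bi-Lipschitz homeomorphisms with the compact-open topology. Sullivan \cite{sul} proved that in dimensions other than four every topological manifold has an essentially unique Lipschitz structure. His approximation and deformation theorems also show that in these dimensions the map
\begin{equation}\label{equ:comp}
\pi_0(Lip(M))\to\pi_0(Homeo(M))
\end{equation}
is a bijection. Donaldson and Sullivan \cite{ds} showed that existence and uniqueness of Lipschitz structures both fail in dimension four. In this paper we settle the corresponding problem for isotopy: {\em if a bi-Lipschitz homeomorphism of a closed $4$-manifold is topologically isotopic to the identity, must it be isotopic to the identity through bi-Lipschitz homeomorphisms?}\\

The smooth version has a negative answer. The first examples are due to Ruberman \cite{rub}, and many more have since been found, mostly by families Seiberg-Witten theory (see the survey \cite{kon}). These results do not decide the Lipschitz problem, since the Dirac operator is not natural under bi-Lipschitz maps. Indeed, Kang, Park and Taniguchi \cite{kpt} have used Seiberg-Witten theory to detect an exotic diffeomorphism which is supported in a ball, and the Alexander trick joins any such map to the identity through bi-Lipschitz homeomorphisms. To our knowledge, no element of the kernel of (\ref{equ:comp}) was previously known.\\

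Our method is as follows. If a product of commutators is Lipschitz isotopic to the identity, then its factors can be completed to an action of a surface group $\pi_1(\Sigma)$ by bi-Lipschitz homeomorphisms. Such an action gives a family of measurable metrics over $\Sigma$, and we study the anti-self-duality equations for this family on an $SO(3)$-bundle with $p_1=-4$. When $b^+=2$, the parametrised moduli space is compact and $1$-dimensional, and its boundary consists of reducibles. Their signed number is a non-zero multiple of an Euler number, which must therefore vanish.

The use of instantons of small energy is due to Fintushel and Stern \cite{fs}, and the analysis for measurable metrics follows Donaldson and Sullivan \cite{ds}. We include proofs of the analytic statements in the form needed for families. Counting reducibles in the family associated to a group action was used in smooth Seiberg-Witten theory by Nakamura \cite{nak}, and by Baraglia \cite{bar1}, who deduced the vanishing of the top Stiefel-Whitney class of $H^+$. The winding of $H^+$ when $b^+=2$ is used to detect smooth mapping classes in \cite{klmm}.\\

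To state the obstruction, let $\Sigma$ be a closed, connected, oriented surface and $\rho:\pi_1(\Sigma)\to Aut(H^2(X,\mathbb Z))$ a representation preserving the intersection form of a $4$-manifold $X$. Let $H^+_\rho\to\Sigma$ be the quotient of the associated flat real bundle by a maximal negative definite subbundle. Up to isomorphism it is independent of the subbundle. We write $-E_8$ for the negative definite $E_8$ lattice.

\begin{theorem}\label{t:vanish}
Let $X$ be a closed, oriented, simply-connected, smooth $4$-manifold with $b^+(X)=2$, and let $H^2(X,\mathbb Z)=L\oplus(-E_8)$ be an orthogonal decomposition. Suppose that $\pi_1(\Sigma)$ acts on $X$ by orientation preserving bi-Lipschitz homeomorphisms, and that the induced representation $\rho$ fixes the summand $-E_8$ pointwise. If $H^+_\rho$ is orientable, then its Euler number is zero.
\end{theorem}

The main application answers the question above.

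\begin{theorem}\label{t:main}
Let $X=\#2\mathbb{CP}^2\#n\overline{\mathbb{CP}^2}$, where $n\ge 11$. There is a diffeomorphism $f:X\to X$ with the following properties:
\begin{itemize}
\item[(i)] $f$ is topologically isotopic to the identity.
\item[(ii)] For $m\neq0$, $f^m$ is not a product of bi-Lipschitz homeomorphisms supported in balls.
\item[(iii)] For $m\neq 0$, $f^m$ is not joined to the identity by any path in $Lip(X)$.
\end{itemize}
In particular the kernel of $\pi_0(Lip(X))\to\pi_0(Homeo(X))$ contains an infinite cyclic group.
\end{theorem}

Together with \cite{kpt}, this shows that in dimension four smooth, Lipschitz and topological isotopy are three different relations on diffeomorphisms.

We also obtain two results on realisation problems. Baraglia \cite{bar2} showed that for the manifolds of Theorem \ref{t:main}, the map from the smooth mapping class group to $Aut(H^2(X,\mathbb Z))$ does not split. The first result extends this to the Lipschitz category and to subgroups of finite index.

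\begin{proposition}\label{p:split}
Let $X$ be any smooth manifold homeomorphic to $\#2\mathbb{CP}^2\#n\overline{\mathbb{CP}^2}$, $n\ge11$. No finite index subgroup of $Aut(H^2(X,\mathbb Z))$ lifts to $\pi_0(Lip(X))$.
\end{proposition}

\begin{proposition}\label{p:action}
Let $X$ be the topological $4$-manifold $\#2\mathbb{CP}^2\#n\overline{\mathbb{CP}^2}$, $n\ge11$. There is a closed oriented surface $\Sigma$ and a representation $\rho:\pi_1(\Sigma)\to Aut(H^2(X,\mathbb Z))$ such that:
\begin{itemize}
\item[(i)] $\rho$ is induced by an action on $X$ by homeomorphisms.
\item[(ii)] For no smooth structure on $X$ is $\rho$ induced by an action by bi-Lipschitz homeomorphisms.
\end{itemize}
\end{proposition}

The restriction $b^+=2$ allows us to work at an energy where bubbling is impossible. We do not treat larger $b^+$, nor the quasiconformal category.\\

Section \ref{sec:asd} develops the instanton theory for measurable metrics. Theorem \ref{t:vanish} is proved in Section \ref{sec:vanish}. In Section \ref{sec:isotopy} we turn it into an obstruction to isotopy, and Section \ref{sec:appl} contains the examples.

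\section{Instantons for measurable metrics}\label{sec:asd}

Throughout this section $X$ is a closed, oriented, simply-connected, smooth $4$-manifold with $b^+(X)=2$ and a smooth metric $g$. We fix a smooth oriented Euclidean bundle $E\to X$ of rank $3$ with
\[
w_2(E)=w\neq0,\qquad p_1(E)=-4,
\]
and identify $E$ with its adjoint bundle.

\subsection{The linear estimate}

A {\em bounded metric} is a measurable metric $\gamma$ with $C^{-1}g\le\gamma\le Cg$ for some $C$. Let $\Lambda^\pm$ be the bundles of self-dual and anti-self-dual forms of $g$. The anti-self-dual forms of $\gamma$ are the graph of a measurable map $\mu:\Lambda^-\to\Lambda^+$ with $\|\mu\|_\infty<1$. Thus $F$ is anti-self-dual for $\gamma$ exactly when
\[
P_\mu F:=F^+-\mu F^-=0 .
\]
For such a form, $-F\wedge F$ is bounded above and below by positive multiples of $|F|^2dvol_g$.

\begin{lemma}\label{l:est}
Given $k<1$, there exist $q\in(2,4)$ and $C$ with the following property. On Euclidean $\mathbb R^4$, for every $\mu$ with $\|\mu\|_\infty\le k$ and every compactly supported $1$-form $a\in W^{1,q}$,
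\[
\|\nabla a\|_{L^q}\le C\left(\|d^*a\|_{L^q}+\|P_\mu da\|_{L^q}\right).
\]
\end{lemma}
\begin{proof}
For a covector $\zeta\neq0$ the form $\zeta\wedge a$ is decomposable, so its two components have equal length. Hence $d^-a=Sd^+a$, where $S$ is a Fourier multiplier whose symbol is smooth, isometric and homogeneous of degree zero. The operator $S$ has norm $1$ on $L^2$ and is bounded on $L^4$. By interpolation $k\|S\|_{L^q}<1$ for $q$ close to $2$, and then
\[
(1-k\|S\|_{L^q})\|d^+a\|_{L^q}\le\|P_\mu da\|_{L^q}.
\]
Now apply the Calder\'on-Zygmund estimate for $d^*\oplus d^+$.
\end{proof}

Fix $k<1$. In this section all $\mu$ on $X$ satisfy $\|\mu\|_\infty\le k$. Cover $X$ by small coordinate balls on which $g$ is close to the Euclidean metric. There the graph of $\mu$ is the graph, for the Euclidean splitting, of a map of norm at most $(1+k)/2$. We fix the exponent $q$ which Lemma \ref{l:est} gives for this bound. Since $q>2$, the inclusions $W^{1,q}\subset L^{2q}$ and $W^{1,2q}\subset C^0$ are compact.

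\subsection{The configuration space}

Choose a smooth connection $A_0$ on $E$ and put
\[
\mathcal A=\{A_0+a\;|\;a\in L^{2q},\ d_{A_0}a\in L^q\}.
\]
This is an affine Banach space, on which the group $\mathcal G$ of $W^{1,2q}$ gauge transformations acts smoothly. Curvature is a smooth map from $\mathcal A$ to $L^q$. Smooth connections are dense, so the Chern-Weil formula holds on $\mathcal A$. Let $\mathcal B=\mathcal A/\mathcal G$, and for $A\in\mathcal A$ let $\Gamma_A$ be its stabiliser and
\[
S_A=\{a\in W^{1,q}\;|\;d_A^*a=0\}.
\]
If $A+a\in\mathcal A$ and $d_A^*a=0$, then $d_{A_0}a$ and $d_{A_0}^*a$ lie in $L^q$, so $a\in S_A$. Thus $S_A$ is the full Coulomb slice in $\mathcal A$.

\begin{lemma}\label{l:config}
Let $A\in\mathcal A$.
\begin{itemize}
\item[(1)] If $A'\in\mathcal A$ is close to $A$ in $L^{2q}$, there is $u\in\mathcal G$ near $1$, depending smoothly on $A'$, with $uA'-A\in S_A$.
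\item[(2)] $\mathcal B$ is Hausdorff, and a neighbourhood of $[A]$ is the quotient of a ball in $S_A$ by $\Gamma_A$.
\item[(3)] $A$ is gauge equivalent to a $W^{1,q}$ connection.
\item[(4)] The operator $D_{A,\mu}=d_A^*\oplus P_\mu d_A:W^{1,q}\to L^q$ is Fredholm of index $-1$. Uniformly in $\mu$,
\begin{equation}\label{equ:apriori}
\|a\|_{W^{1,q}}\le C_A\left(\|D_{A,\mu}a\|_{L^q}+\|a\|_{L^q}\right).
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
The map $d_A^*d_A:W^{1,2q}\to W^{-1,2q}$ is a compact perturbation of the Laplacian, so has index zero. Its kernel consists of the parallel sections. Its image is therefore their annihilator, which contains $d_A^*(L^{2q})$. The implicit function theorem gives (1). Part (2) then follows by the usual argument \cite[\S4.2]{dk}, using compactness of $W^{1,2q}\subset C^0$.

For (3), apply (1) to a smooth $A'$. The Coulomb condition is symmetric in the two connections, so $u^{-1}A-A'\in S_{A'}$.

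For (4), multiplication by $A-A_0$ is compact from $W^{1,q}$ to $L^q$. So Lemma \ref{l:est} and a partition of unity give (\ref{equ:apriori}). The operators $D_{A,t\mu}$, $0\le t\le1$, thus form a continuous path of semi-Fredholm operators. Their common index is the classical one, $-2p_1(E)-3(1+b^+(X))=-1$.
\end{proof}

The point of this choice of $\mathcal A$ is its invariance. Let $h$ be an orientation preserving bi-Lipschitz homeomorphism with $h^*w=w$. The bundles $h^*E$ and $E$ have the same $w_2$ and $p_1$, so they are isomorphic \cite{dw}. By approximation the isomorphism may be taken Lipschitz. Pullback by $h$ is bounded on $L^p$ forms and commutes with $d$. So $h$ induces an affine automorphism of $\mathcal A$, well defined up to $\mathcal G$ and compatible with curvature. The induced map of $\mathcal B$ is smooth in slice charts, by Lemma \ref{l:config}(1). Finally, $P_\mu$ identifies $L^q(\Lambda^+\otimes E)$ with the space of $E$-valued $L^q$ $2$-forms modulo those anti-self-dual for $\gamma$. Hence $h$ carries the equation $P_\mu F_A=0$ for $\gamma$, together with its target space, to the equation for $h^*\gamma$.

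\subsection{Compactness}

We use two theorems of Uhlenbeck \cite{uhl}. First, a $W^{1,q}$ connection on the unit ball with $\|F\|_{L^2}$ sufficiently small has a gauge in which $d^*a=0$, $a\in W^{1,q}$ and $\|a\|_{W^{1,2}}\le C\|F\|_{L^2}$. Second, on a compact $4$-manifold, possibly with boundary, a sequence of $W^{1,q}$ connections with curvature bounded in $L^q$ has a subsequence converging weakly in $W^{1,q}$ after gauge transformations.

\begin{proposition}\label{p:compact}
Suppose that $\mu_i\to\mu$ in $L^\infty$ and that $A_i\in\mathcal A$ satisfy $P_{\mu_i}F_{A_i}=0$. Then a subsequence of $[A_i]$ converges in $\mathcal B$.
\end{proposition}
\begin{proof}
We may assume $A_i\in W^{1,q}$. Consider one of these connections on a coordinate ball, rescaled to be the unit ball $B$, and suppose that $\|F\|_{L^2(B)}$ is small. In Uhlenbeck's gauge we have $d^*a=0$ and $P_{\mu_i}da=-P_{\mu_i}(a\wedge a)$. Let $\chi$ be a cutoff function equal to $1$ on $\frac12B$ and let $r=4q/(4-q)$. Lemma \ref{l:est} and H\"older's inequality give
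\[
\|\chi a\|_{W^{1,q}}\le C\|a\|_{L^4}\left(1+\|\chi a\|_{L^r}\right).
\]
As $W^{1,q}\subset L^r$ and $\|a\|_{L^4}\le C\|F\|_{L^2}$ is small, the last term can be absorbed. We obtain
\begin{equation}\label{equ:eps}
\|F\|_{L^q(\frac12B)}\le C\|F\|_{L^2(B)},
\end{equation}
with constants independent of $i$ and of the scale.

Let $\kappa_i$ be the Chern-Weil form of $A_i$ representing $-p_1(E)/4$. It is a positive measure of total mass $1$, uniformly comparable to $|F_{A_i}|^2$. Pass to a subsequence for which $\kappa_i$ converges weakly to a measure $\kappa$.

Suppose that $\kappa$ has an atom of mass $m>0$ at $x$. Choose radii $r_i\to0$ so slowly that $\kappa_i(B(x,r_i))\to m$ and the mass of the annulus $r_i/4<|y-x|<4r_i$ tends to zero. Rescale by $r_i$. By (\ref{equ:eps}) the curvatures tend to zero in $L^q$ on the annulus with radii $1/2$ and $2$. After gauge transformations a subsequence converges weakly in $W^{1,q}$ there to a flat connection, which is trivial. So in suitable trivialisations $a_i\to0$ in $L^4$ and $da_i\to0$ in $L^2$. Cutting off $a_i$ produces connections on $SO(3)$-bundles over $S^4$ for which $-p_1/4$ tends to $m$. On $S^4$ this number is an integer, so $m=1$ and $\kappa$ is concentrated at $x$. Then (\ref{equ:eps}) and weak compactness give a flat connection on the complement of a ball about $x$. This complement is simply-connected, so $w=0$, a contradiction.

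Hence $\kappa$ has no atoms, and by (\ref{equ:eps}) the curvatures are bounded in $L^q(X)$. After gauge transformations, a subsequence converges weakly in $W^{1,q}$, and so strongly in $L^{2q}$, to some $A$ with $P_\mu F_A=0$. By Lemma \ref{l:config}(1) we may assume that $a_i=A_i-A$ lies in $S_A$ and tends to zero in $L^{2q}$. Then
\[
P_{\mu_i}d_Aa_i=(\mu_i-\mu)F_A^--P_{\mu_i}(a_i\wedge a_i)\to0\quad\text{in }L^q,
\]
and (\ref{equ:apriori}) shows that $a_i\to0$ in $W^{1,q}$.
\end{proof}

\subsection{Reducibles and orientations}\label{sec:red}

The axis of a non-trivial element of $\Gamma_A$ is a parallel line subbundle of $E$. As $X$ is simply-connected, it is spanned by a parallel unit section $\varphi$. Two independent parallel sections would trivialise $E$. So either $\Gamma_A=1$, or $\Gamma_A$ is the circle of rotations about $\varphi$, and $\varphi$ is unique up to sign. In the second case we call $(A,\varphi)$ a {\em reducible pair}. The Euler class of $\varphi^\perp$ belongs to
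\[
\Xi=\{\xi\in H^2(X,\mathbb Z)\;|\;\xi\equiv w\ ({\rm mod}\ 2),\ \xi^2=-4\}.
\]
Every $\xi\in\Xi$ occurs. Curvature identifies the gauge classes of pairs of class $\xi$ with the affine space of closed $L^q$ $2$-forms representing $\xi$, up to a fixed normalising factor.

At a reducible pair, $D_{A,\mu}$ is the sum of the scalar operator $d^*\oplus P_\mu d$ and a complex linear operator on $\varphi^\perp$-valued forms, which we call the {\em normal operator}. Both are Fredholm, and deforming $\mu$ to zero shows that the scalar operator has index $-3$. Hence the normal operator has complex index $1$.

An exact form $\omega$ with $P_\mu\omega=0$ vanishes, because $\int\omega\wedge\omega=0$. The scalar operator is therefore injective, and the cokernel $\mathcal H_\mu$ of $P_\mu d$ has dimension $2$. Let $H^-_\mu$ be the kernel of the map
\[
H^2(X,\mathbb R)\to\mathcal H_\mu,\qquad[\omega]\mapsto[P_\mu\omega].
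\]
Its elements have anti-self-dual representatives, so it is negative definite. It has codimension at most $2$. Thus $H^-_\mu$ is a maximal negative definite subspace and
\begin{equation}\label{equ:coker}
\mathcal H_\mu\cong H^2(X,\mathbb R)/H^-_\mu .
\end{equation}
These spaces vary smoothly with $\mu\in L^\infty$. We orient them continuously.

We need two facts about orientations from \cite[\S3]{don} (see also \cite[\S7.1.6]{dk}).
\begin{itemize}
\item The determinant line of $D_{A,\mu}$ has a gauge invariant orientation $o$.
\item At a reducible pair of class $\xi$, the section $\varphi$, the orientation of $\mathcal H_\mu$ and the complex structure of the normal operator give a second orientation $\epsilon(\xi)o$. The signs $\epsilon(\xi)=\pm1$ satisfy
\begin{equation}\label{equ:signs}
\epsilon(\xi)\epsilon(\xi')=(-1)^{((\xi-\xi')/2)^2}.
\end{equation}
\end{itemize}
These are proved for smooth connections and $\mu=0$. They hold in our setting by continuity. Indeed, $\mu$ deforms linearly to zero, the space $\mathcal A$ and the spaces of reducible connections with given $\varphi$ are affine, and each component of $\mathcal G$ contains a smooth element.

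\section{A vanishing result for Lipschitz actions}\label{sec:vanish}

We now prove Theorem \ref{t:vanish}. Write $\Pi=\pi_1(\Sigma)$, let $\widetilde\Sigma$ be the universal cover, and let $e$ be the Euler number of $H^+_\rho$. Choose $v\in-E_8$ with $v^2=-4$. Let $E$ be the sum of a trivial real line and the complex line bundle with Chern class $v$. Then $w=v$ mod $2$ is non-zero and $\Pi$-invariant, and $p_1(E)=-4$.

\subsection{The family of equations}

Take a compactly supported smooth function $\chi\ge0$ on $\widetilde\Sigma$ whose $\Pi$-translates sum to $1$, and define
\[
\gamma_b=\sum_{h\in\Pi}\chi(h^{-1}b)\,h_*g,\qquad b\in\widetilde\Sigma .
\]
These are bounded metrics which depend smoothly on $b$ in the $L^\infty$ norm, and $\gamma_{hb}=h_*\gamma_b$. Let $\mu_b$ be the corresponding maps. Choose a closed disc $K\subset\widetilde\Sigma$ whose interior surjects onto $\Sigma$. (If $\Sigma=S^2$ the theorem is trivial, so we exclude this case.) Apply Section \ref{sec:asd} with $k=\sup_{b\in K}\|\mu_b\|_\infty$.

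The expressions $P_{\mu_b}F_A$ define a section $s$ of a Banach bundle over
\[
\mathbb B=(\widetilde\Sigma\times\mathcal B)/\Pi .
\]
Here, as below, bundles and sections are understood equivariantly in slice charts. The section $s$ is Fredholm over $K$, and hence everywhere by equivariance. Its zero set $Z$ is compact by Proposition \ref{p:compact}. On the irreducible locus $s$ has index $-1+2=1$.

Since $\widetilde\Sigma$ is simply-connected, the orientation $o$ extends from $K$ over $\widetilde\Sigma\times\mathcal A$. On the irreducible locus the determinant line is that of the linearised equation on $\mathcal B$, so $\Pi$ acts on it. This locus is connected, so each element of $\Pi$ either preserves or reverses $o$. Passing to a cover of $\Sigma$ of degree at most two, we may assume that $\Pi$ preserves $o$. This does not affect whether $e$ vanishes.

\subsection{Counting reducibles}

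Write $H^-_b=H^-_{\mu_b}$. The map $b\mapsto H^-_b$ is equivariant, and by (\ref{equ:coker}) the spaces $\mathcal H_{\mu_b}$ form the bundle $H^+_\rho$. Let $\xi\in\Xi$ have stabiliser $\Pi_\xi$. Then $\xi$ defines a section $\bar\xi$ of the pullback of $H^+_\rho$ to $\Sigma_\xi=\widetilde\Sigma/\Pi_\xi$, which vanishes where $\xi\in H^-_b$.

For any compact set of maximal negative definite subspaces, only finitely many integral classes of square $-4$ lie in one of them. So $\bar\xi$ has compact zero set, and this set is empty for all but finitely many $\Pi$-orbits in $\Xi$. Let $n(\xi)$ be the algebraic number of zeros of $\bar\xi$.

\begin{lemma}\label{l:count}
We have $n(\xi)=e$ if $\xi\in-E_8$, and $n(\xi)=0$ otherwise.
\end{lemma}
\begin{proof}
If $\xi\in-E_8$ then $\Sigma_\xi=\Sigma$, and the first claim is clear.

By the finiteness just noted, $n(\xi)$ is unchanged by equivariant homotopies of $b\mapsto H^-_b$. The space of maximal negative definite subspaces is contractible. So we may assume that $H^-_b=N_b\oplus((-E_8)\otimes\mathbb R)$, with $N_b\subset L\otimes\mathbb R$. Suppose that $\xi=\xi_1+\xi_2\in H^-_b$, where $\xi_1\in L$ and $\xi_2\in-E_8$. As $\xi_2\equiv v$ mod $2$, the class $\xi_2$ is non-zero and $\xi_2^2\equiv0$ mod $4$. Hence $\xi_2^2\le-4$ and $\xi_1^2\ge0$. But $\xi_1$ lies in the negative definite space $N_b$, so $\xi_1=0$. Thus $\bar\xi$ has no zeros unless $\xi\in-E_8$.
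\end{proof}

By (\ref{equ:signs}) and the invariance of $v$, the sign $\epsilon(\xi)$ depends only on the $\Pi$-orbit of $\xi$.

\begin{lemma}\label{l:cob}
$\sum_{[\xi]\in\Xi/\Pi}\epsilon(\xi)n(\xi)=0$.
\end{lemma}
\begin{proof}
We perturb $s$ in three steps. Fredholm maps are locally proper. So if we add to $s$ a sufficiently small linear combination of finitely many given $C^2$ sections, the zeros in a suitable neighbourhood of $Z$ form a compact set, along which the section is still Fredholm. We discard all other zeros. Each slice has $\Gamma_A$-invariant $C^2$ bump functions, since $\int(|a|^q+|\nabla_Aa|^q)$ is $C^2$ for $q>2$. This regularity suffices for Sard's theorem in index at most $1$.

{\em Step 1.} The space of reducible pairs over $\Sigma$ is a double cover of the reducible locus of $\mathbb B$. It has one component for each orbit $[\xi]$, which is an affine bundle over $\Sigma_\xi$. On this component $s$ takes values in scalar forms and is affine on each fibre, with injective linear part and cokernel $\mathcal H_{\mu_b}$. The induced section of the cokernel bundle is a fixed multiple of $\bar\xi$. So the restriction of $s$ has index zero and its algebraic number of zeros is $n(\xi)$.

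Add a small generic combination of sections $\beta\,\eta\otimes\varphi$, where $\beta$ is a bump function in a chart centred at a reducible and $\eta\in L^q(\Lambda^+)$. By compactness, finitely many of these span the cokernels at all reducible zeros. We may thus make the restriction of $s$ to the reducible locus transverse. There are now finitely many reducible zeros, with the same algebraic counts.

{\em Step 2.} At each of these zeros the normal operator has complex index $1$. It becomes surjective after adding a small complex linear map $T$ of finite rank. Add $\beta\,T(a_\perp)$ to $s$, where $a_\perp$ is the $\varphi^\perp$-component of the slice coordinate and $\beta=1$ near the zero. This does not change $s$ on the reducible locus.

The full linearisation, including the directions along $\Sigma$, is now onto. Its kernel is $\mathbb C$, on which $\Gamma_A$ acts with weight one. So near this point the zero set in $\mathbb B$ is a half-open interval $\mathbb C/S^1$. The determinant line is the product of the determinant lines of the scalar and normal parts. By the definition of $\epsilon(\xi)$, the orientation of the endpoint is therefore $\epsilon(\xi)$ times its sign as a zero in Step 1, up to a universal sign.

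{\em Step 3.} Outside small neighbourhoods of these endpoints, the zero set is a compact set of irreducibles. A small generic combination of finitely many sections supported in irreducible charts makes $s$ transverse there too.

The zero set is now a compact oriented $1$-manifold whose boundary consists of the reducible zeros. The signed count of its boundary is zero. Each reducible corresponds to two reducible pairs, so the sum in the lemma is twice this count, up to sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vanish}]
The set $\Xi_0=\Xi\cap(-E_8)$ is finite, contains $v$, and is fixed pointwise by $\Pi$. For $\xi\in\Xi_0$ the class $(\xi-v)/2$ lies in the even lattice $-E_8$, so $\epsilon(\xi)=\epsilon(v)$ by (\ref{equ:signs}). Lemmas \ref{l:count} and \ref{l:cob} give $|\Xi_0|\,\epsilon(v)\,e=0$. Hence $e=0$.
\end{proof}

\section{Obstructions to Lipschitz isotopy}\label{sec:isotopy}

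Let $\mathcal N(X)\subset Lip(X)$ be the subgroup generated by the elements supported in smoothly embedded closed $4$-balls.

\begin{lemma}\label{l:frag}
The identity path component of $Lip(X)$ is contained in $\mathcal N(X)$.
\end{lemma}
\begin{proof}
Sullivan \cite{sul} proved the Edwards-Kirby deformation theorem for locally bi-Lipschitz embeddings. This part of his work holds in every dimension, including four; see also \cite[\S3]{tv}. As in \cite[Corollary 1.3]{ek}, it implies that every element of $Lip(X)$ sufficiently $C^0$-close to the identity is a product of bi-Lipschitz homeomorphisms supported in balls. So $\mathcal N(X)$ is an open subgroup, and it contains the identity component.
\end{proof}

The next lemma is Mather's infinite repetition trick \cite{mat}.

\begin{lemma}\label{l:comm}
A bi-Lipschitz homeomorphism $h$ supported in a ball is a commutator of two bi-Lipschitz homeomorphisms supported in a ball.
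\end{lemma}
\begin{proof}
Choose a chart $\mathbb R^4\subset X$ in which $h$ is supported in the unit ball $B$ centred at $(4,0,0,0)$. Let $t$ be a compactly supported diffeomorphism of $\mathbb R^4$ with $t(x)=x/2$ for $|x|\le6$. The balls $t^j(B)$, $j\ge0$, are disjoint and converge to the origin. The maps $t^jht^{-j}$ all have the same bi-Lipschitz constant, so $u=\prod_{j\ge0}t^jht^{-j}$ is bi-Lipschitz. Then $h=utu^{-1}t^{-1}$.
\end{proof}

\begin{proposition}\label{p:obstr}
Let $X$ be as in Theorem \ref{t:vanish}. Let $\rho:\pi_1(\Sigma)\to Aut(H^2(X,\mathbb Z))$ fix $-E_8$ pointwise, and suppose that $H^+_\rho$ is orientable with Euler number $e\neq0$. Suppose that the images of standard generators $\alpha_1,\beta_1,\dots,\alpha_l,\beta_l$ of $\pi_1(\Sigma)$ are induced by $a_1,b_1,\dots,a_l,b_l\in Lip(X)$, and put $f=[a_1,b_1]\cdots[a_l,b_l]$. Then $f^m\notin\mathcal N(X)$ for all $m\neq0$.
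\end{proposition}
\begin{proof}
Suppose that $f^m\in\mathcal N(X)$ with $m>0$. By Lemma \ref{l:comm} there is a relation
\begin{equation}\label{equ:rel}
\left([a_1,b_1]\cdots[a_l,b_l]\right)^m[u_1,t_1]\cdots[u_j,t_j]=1
\end{equation}
in $Lip(X)$, where the $u_i,t_i$ are supported in balls and so act trivially on cohomology. This defines a bi-Lipschitz action of $\pi_1(\Sigma')$, where $\Sigma'$ has genus $ml+j$. The action preserves orientation, since it preserves the intersection form.

The induced representation $\rho'$ is the pullback of $\rho$ by a map $\Sigma'\to\Sigma$ of degree $m$, namely the one which collapses the last $j$ handles and sends each of the $m$ blocks of $l$ handles onto $\Sigma$. So $H^+_{\rho'}$ has Euler number $me\neq0$, contradicting Theorem \ref{t:vanish}.
\end{proof}

\section{Some applications}\label{sec:appl}

\subsection{A surface group of isometries}

Let $n\ge11$ and let $H$ be the intersection lattice of $\#2\mathbb{CP}^2\#n\overline{\mathbb{CP}^2}$. By the classification of odd indefinite unimodular forms,
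\[
H\cong L\oplus(-E_8),\qquad L=2(1)\oplus(n-8)(-1).
\]

\begin{lemma}\label{l:fuchs}
There is a closed oriented surface $\Sigma$ and an injective homomorphism $\rho:\pi_1(\Sigma)\to Aut(H)$ fixing $-E_8$ pointwise, such that $H^+_\rho$ is orientable with non-zero Euler number.
\end{lemma}
\begin{proof}
Let $x_1,x_2,y_1,\dots,y_{n-8}$ be the diagonal basis of $L$, and let $M$ be the span of $x_1,x_2$ and $y_1+y_2+y_3$. Its quadratic form is $x^2+y^2-3z^2$, which has no non-trivial rational zero. So $SO(M)$ is a cocompact lattice in $SO(2,1)$. Let $\Pi$ consist of its elements which lie in the identity component of $SO(2,1)$ and are congruent to $1$ mod $3$. This subgroup is torsion-free and of finite index. Hence $\Sigma=\mathbb H^2/\Pi$ is a closed oriented hyperbolic surface, where $\mathbb H^2\subset M\otimes\mathbb R$ is one sheet of the hyperboloid $b^2=-1$.

Let $h\in\Pi$. The orthogonal projection of $H$ to $M\otimes\mathbb Q$ lies in $\frac13M$, which $h-1$ maps into $M$. So extending $h$ by the identity on $M^\perp$ gives an isometry of $H$. This defines $\rho$.

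The subspaces $\mathbb Rb\oplus(M^\perp\otimes\mathbb R)$, $b\in\mathbb H^2$, form an equivariant family of maximal negative definite subspaces. The quotient at $b$ is $T_b\mathbb H^2$. Thus $H^+_\rho\cong T\Sigma$, whose Euler number is non-zero.
\end{proof}

\subsection{Exotic Lipschitz mapping classes}

\begin{proof}[Proof of Theorem \ref{t:main}]
The manifold $X$ is the connected sum of $S^2\times S^2$ with the indefinite manifold $\mathbb{CP}^2\#(n-1)\overline{\mathbb{CP}^2}$. By Wall \cite[Theorem 2]{wall}, every isometry of $H^2(X,\mathbb Z)$ is therefore induced by a diffeomorphism. Take $\rho$ from Lemma \ref{l:fuchs}, choose diffeomorphisms $a_i,b_i$ inducing the images of the standard generators, and let $f=[a_1,b_1]\cdots[a_l,b_l]$.

Then $f$ acts trivially on cohomology. By Quinn's theorem \cite{qui,gghkp} it is topologically isotopic to the identity, which is (i). Part (ii) is Proposition \ref{p:obstr}, and (iii) follows from (ii) and Lemma \ref{l:frag}.
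\end{proof}

\subsection{Realisation problems}

\begin{proof}[Proof of Proposition \ref{p:split}]
Suppose that a finite index subgroup lifts. Its preimage under the homomorphism of Lemma \ref{l:fuchs} is the fundamental group of a finite cover of $\Sigma$, on which the Euler number is still non-zero. Represent the lifts of standard generators of this group by $a_i,b_i\in Lip(X)$. The product of their commutators lies in the identity path component, hence in $\mathcal N(X)$ by Lemma \ref{l:frag}. This contradicts Proposition \ref{p:obstr}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:action}]
Let $f,a_i,b_i$ be as in the proof of Theorem \ref{t:main}. As $f$ is topologically isotopic to the identity, $f^{-1}$ is a product of homeomorphisms supported in balls \cite[Corollary 1.3]{ek}. The proof of Lemma \ref{l:comm} writes each of these as a commutator of homeomorphisms supported in a ball. We obtain a relation (\ref{equ:rel}) in $Homeo(X)$ with $m=1$, and so an action of a surface group by homeomorphisms. Its representation on cohomology fixes $-E_8$ pointwise and has non-zero Euler number. This representation satisfies (i) by construction, and (ii) by Theorem \ref{t:vanish}.
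\end{proof}

\begin{thebibliography}{99}

\bibitem{bar1}D. Baraglia, Obstructions to smooth group actions on $4$-manifolds from families Seiberg-Witten theory, {\em Adv. Math.} {\bf 354} (2019), 106730.
\bibitem{bar2}D. Baraglia, On the mapping class groups of simply-connected smooth $4$-manifolds, arXiv:2310.18819.
\bibitem{dw}A. Dold, H. Whitney, Classification of oriented sphere bundles over a $4$-complex, {\em Ann. of Math.} (2) {\bf 69} (1959), 667-677.
\bibitem{don}S. K. Donaldson, The orientation of Yang-Mills moduli spaces and $4$-manifold topology, {\em J. Differential Geom.} {\bf 26} (1987), 397-428.
\bibitem{dk}S. K. Donaldson, P. B. Kronheimer, {\em The geometry of four-manifolds}. Oxford University Press, 1990.
\bibitem{ds}S. K. Donaldson, D. P. Sullivan, Quasiconformal $4$-manifolds, {\em Acta Math.} {\bf 163} (1989), 181-252.
\bibitem{ek}R. D. Edwards, R. C. Kirby, Deformations of spaces of imbeddings, {\em Ann. of Math.} (2) {\bf 93} (1971), 63-88.
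\bibitem{fs}R. Fintushel, R. J. Stern, $SO(3)$-connections and the topology of $4$-manifolds, {\em J. Differential Geom.} {\bf 20} (1984), 523-539.
\bibitem{gghkp}D. Gabai, D. Gay, D. Hartman, V. Krushkal, M. Powell, Pseudo-isotopies of simply connected $4$-manifolds, arXiv:2311.11196.
\bibitem{kpt}S. Kang, J. Park, M. Taniguchi, Exotic diffeomorphisms and psc metrics on the $4$-sphere, arXiv:2611.37808.
\bibitem{kon}H. Konno, Diffeomorphism groups and gauge theory for families, arXiv:2604.15087.
\bibitem{klmm}H. Konno, J. Lin, A. Mukherjee, J. Mu\~noz-Ech\'aniz, On four-dimensional Dehn twists and Milnor fibrations, arXiv:2409.11961.
\bibitem{mat}J. N. Mather, The vanishing of the homology of certain groups of homeomorphisms, {\em Topology} {\bf 10} (1971), 297-298.
\bibitem{nak}N. Nakamura, Smoothability of $\mathbb Z\times\mathbb Z$-actions on $4$-manifolds, {\em Proc. Amer. Math. Soc.} {\bf 138} (2010), 2973-2978.
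\bibitem{qui}F. Quinn, Isotopy of $4$-manifolds, {\em J. Differential Geom.} {\bf 24} (1986), 343-372.
\bibitem{rub}D. Ruberman, An obstruction to smooth isotopy in dimension $4$, {\em Math. Res. Lett.} {\bf 5} (1998), 743-758.
\bibitem{sul}D. Sullivan, Hyperbolic geometry and homeomorphisms, {\em Geometric topology} (Athens, Ga., 1977), 543-555, Academic Press, 1979.
\bibitem{tv}P. Tukia, J. V\"ais\"al\"a, Lipschitz approximation and quasiconformal extension, {\em Ann. Acad. Sci. Fenn. Ser. A I Math.} {\bf 6} (1981), 303-342.
\bibitem{uhl}K. K. Uhlenbeck, Connections with $L^p$ bounds on curvature, {\em Comm. Math. Phys.} {\bf 83} (1982), 31-42.
\bibitem{wall}C. T. C. Wall, Diffeomorphisms of $4$-manifolds, {\em J. London Math. Soc.} {\bf 39} (1964), 131-140.

\end{thebibliography}

\end{document}
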